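\documentclass[]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}

\title{\large\bf HUA-PICKRELL MEASURES AND BULK UNIVERSALITY FOR POLYNOMIALS IN WIGNER MATRICES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the local spectral statistics of every self-adjoint noncommutative polynomial in complex Wigner matrices, at every fixed energy outside a finite set. If the polynomial is not composite, the bulk limit is the $\mathsf{Sine_2}$ process. In general the limit is a superposition of independent sine processes. The eigenvector entries are asymptotically Gaussian and independent of the eigenvalues. We obtain this by showing that the Cayley transforms of finite corners of the resolvent, at a real energy, become invariant under the unitary group. This identifies the limit, on the boundary of the graph of spectra, as the Hua-Pickrell measure with parameter $s=0$.
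\end{abstract}

\section{Introduction}

This paper determines the local eigenvalue and eigenvector statistics of an arbitrary self-adjoint polynomial in complex Wigner matrices. The proof establishes convergence to the Hua-Pickrell measure with parameter $s=0$ on the boundary $\Omega$ of the graph of spectra.

Borodin and Olshanski \cite{BO} discovered that this measure is the $\mathsf{Sine_2}$ process in reciprocal coordinates. Assiotis \cite{As} constructed Feller dynamics preserving it, by arguing on each finite level of the graph and then passing to the boundary. We use the same passage to prove universality. On level $k$ the measure is the Cayley image of Haar measure on $\mathbb{U}(k)$, so it is characterized by a symmetry. We show that this symmetry emerges in the $k\times k$ corners of the resolvent.

For a single Wigner matrix, fixed energy universality and the normality of eigenvectors were proved in \cite{BEYY,BY} by means of Dyson Brownian motion. That method does not apply directly to a polynomial, because adding Gaussian noise to the variables does not add a GUE matrix to the polynomial. The global spectrum is described by free probability \cite{HT,An1}. Local laws were proved for the anticommutator by Anderson \cite{An2}, and under stability hypotheses by Erd\H{o}s, Kr\"uger and Nemish \cite{EKN}. Local statistics were found by Figalli and Guionnet \cite{FG} for small polynomial perturbations of one matrix in invariant models, and by Che and Landon \cite{CL} for sums of randomly rotated matrices. We know of no earlier result for general polynomials, even with Gaussian entries.

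Closest in spirit is the work of Bourgade and Huang \cite{BH}, who characterize the sine processes by their loop equations and deduce universality from approximate versions of these. We use a different characterization, which also sees the eigenvectors. The matrix Cauchy law for corners of the resolvent was derived for invariant ensembles by Fyodorov, Khoruzhenko and Nock \cite{FKN}. For the scalar Cauchy law see \cite{AW}.

We now state the result. A \textit{Wigner tuple} is a tuple $X=(X_1,\dots,X_d)$ of $N\times N$ Hermitian matrices such that the vectors $(X_r(i,j))_{r\le d}$, $i\le j$, are independent and centred, and
\begin{align*}
\E\big[X_r(i,j)X_{r'}(i',j')\big]=N^{-1}\delta_{rr'}\delta_{ij'}\delta_{ji'},\qquad
\E\big|\sqrt N X_r(i,j)\big|^n\le C_n\quad\text{for all }n.
\end{align*}
This covers independent complex Wigner matrices, with discrete entries allowed. It also covers the Hermitian and anti-Hermitian parts of complex i.i.d.\ matrices.

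A nonconstant $Q\in\C\langle x_1,\dots,x_d\rangle$ is \textit{composite} if $Q=p(Q')$ for a univariate polynomial $p$ of degree at least two. Every nonconstant self-adjoint $P$ can be written as $P=p(Q)$ with $p$ real and $Q$ self-adjoint and not composite (Lemma \ref{decomp}). Let $\rho$ be the density of the spectral distribution of $Q(s_1,\dots,s_d)$, where the $s_r$ are free standard semicircular elements. It is analytic outside a finite set. Let $\lambda_j,v_j$ be the eigenvalues and unit eigenvectors of $P(X)$. Fix $k$ and put $w_j=\sqrt N(v_j(1),\dots,v_j(k))^T$.

\begin{thm}\label{main}
Let $P=p(Q)$ be as above. There is a finite set $\mathcal{E}\subset\R$, depending only on $P$, such that for every $E\notin\mathcal{E}$ and all Wigner tuples the marked point process
\begin{align*}
\sum_{j=1}^N\delta_{\left(N(\lambda_j-E),\,w_jw_j^*\right)}
\end{align*}
converges in distribution, in the vague topology, as $N\to\infty$. The limit is a superposition of independent $\mathsf{Sine_2}$ processes, one of intensity $\rho(y)/|p'(y)|$ for each real solution $y$ of $p(y)=E$. The marks are independent copies of $ww^*$, with $w$ a standard complex Gaussian vector in $\C^k$.

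In particular, if $P$ is not composite, the limit at all but finitely many bulk energies is a single $\mathsf{Sine_2}$ process.
\end{thm}

A polynomial is not composite if its top degree part is not a multiple of a proper power. Examples are $x_1x_2+x_2x_1$, $i[x_1,x_2]$, $x_1^2+x_2^2$ and $x_1x_2x_1$. For $P=x_1^2$ two sine processes appear. We do not treat real symmetric matrices or the exceptional energies, which include the spectral edges.

In Section \ref{secboundary} we recall the space $\Omega$ and reduce the theorem to a statement about corners of the resolvent. In Section \ref{secdyson} we linearize $Q$ and study its Dyson equation. The main point there is that the two-body stability operator has a one dimensional kernel. This comes from the factorization theory of noncommutative polynomials \cite{HKV,Vo}.

In Section \ref{secestimates} we deduce a weak form of eigenstate thermalization, in the spirit of \cite{CES}. Section \ref{secinvariance} contains the central argument. We construct a vector field on the space of matrix tuples that rotates the Cayley transform of a resolvent corner and almost preserves the law of $X$. Its cost is made small by averaging over many scales, as in proofs of the Mermin-Wagner theorem \cite{Pf}. Theorem \ref{main} is proved at the end of that section. The appendix proves the entrywise local law in the form we need.

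\section{The boundary of the graph of spectra and the Hua-Pickrell measure}\label{secboundary}

We recall some facts from \cite{OV,BO,As}. The space $\Omega$ consists of the points $\omega=(\alpha^+,\alpha^-,\gamma_1,\delta)$, where $\alpha^\pm$ are nonincreasing nonnegative sequences, $\gamma_1\in\R$, and
$\gamma_2=\delta-\sum(\alpha_i^+)^2-\sum(\alpha_i^-)^2\ge0$. It carries the product topology. Writing $(x_j)$ for the nonzero numbers among the $\alpha_i^+$ and $-\alpha_i^-$, put
\begin{align*}
F_\omega(t)=e^{i\gamma_1t-\gamma_2t^2/2}\prod_j\frac{e^{-ix_jt}}{1-ix_jt},\qquad t\in\R.
\end{align*}
The function $F_\omega$ determines $\omega$, and $F_\omega(t)$ is continuous in $\omega$.

Let $\mathsf{C}_k$ be a $k\times k$ Hermitian matrix with density proportional to $\det(1+Y^2)^{-k}$. Equivalently, $(\mathsf{C}_k-i)(\mathsf{C}_k+i)^{-1}$ is Haar distributed on $\mathbb{U}(k)$. The Hua-Pickrell measure $\mu^0_{HP}$ on $\Omega$ satisfies
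\begin{align}\label{HP}
\int\prod_{c=1}^kF_\omega(t_c)\,\mu^0_{HP}(d\omega)=\E\exp\Big(i\sum_{c=1}^kt_c\,\mathsf{C}_k(c,c)\Big).
\end{align}
By \cite[Theorem I]{BO}, the points $1/(\pi x_j)$ form under $\mu^0_{HP}$ a $\mathsf{Sine_2}$ process of intensity one.

A \textit{probe} is an $N\times k$ matrix $U$, with $k$ fixed, whose columns are distinct coordinate vectors or vectors $N^{-1/2}\phi$. Here the $\phi$ are standard complex Gaussian vectors, independent of each other and of everything else.

\begin{prop}\label{criterion}
Let $\mathsf{H}$ be random $N\times N$ Hermitian matrices, and define $\lambda_j,v_j,w_j$ from $\mathsf{H}$ as above. Let $E_1,\dots,E_q$ be distinct real numbers which, with probability tending to one, are not eigenvalues. Let $\Im m_a>0$. Suppose that for every probe the matrices
\begin{align}\label{corner}
Y^a=\frac{U^*(\mathsf{H}-E_a)^{-1}U-\Re m_a}{\Im m_a},\qquad a\le q,
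\end{align}
converge jointly in distribution to independent copies of $\mathsf{C}_k$. Then the processes $\sum_j\delta_{(N(\lambda_j-E_a),w_jw_j^*)}$ converge jointly to independent $\mathsf{Sine_2}$ processes of intensities $\Im m_a/\pi$, with independent marks distributed as $ww^*$.
\end{prop}

\begin{proof}
Take first $q=1$ and drop the index. Put $x_j=(N\Im m\,(\lambda_j-E))^{-1}$. Let $\omega_N\in\Omega$ have these points, $\gamma_2=0$ and $\gamma_1=\sum x_j-\Re m/\Im m$. Define the matrix valued measure $\nu_N=\sum x_j^2w_jw_j^*\delta_{x_j}$.

Use a probe consisting of $e_1,\dots,e_k$ followed by Gaussian columns. If $c$ is a Gaussian column, then
\begin{align*}
Y_{cc}=\sum_jx_j|\zeta_j|^2-\frac{\Re m}{\Im m},\qquad (Y_{bc})_{b\le k}=\sum_jx_jw_j\zeta_j,
\end{align*}
where the $\zeta_j=v_j^*\phi$ are, given $\mathsf{H}$, independent standard complex Gaussians. Hence for $t\in\R$ and $\theta\in\C^k$,
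\begin{align*}
\E\Big[e^{itY_{cc}+2i\Re\sum_b\bar\theta_bY_{bc}}\,\Big|\,\mathsf{H}\Big]
=F_{\omega_N}(t)\exp\Big(-\int\frac{\theta^*\nu_N(dx)\theta}{1-itx}\Big)=:F_{t,\theta}(\omega_N,\nu_N).
\end{align*}
Different Gaussian columns are conditionally independent. So the expectation of any finite product of the $F_{t,\theta}(\omega_N,\nu_N)$ converges, to a value of the characteristic function of a Hua-Pickrell matrix.

The pair $(\omega_N,\nu_N)$ is tight, with the weak topology for $\nu_N$. Indeed, $Y_{cc}$ is tight and $|F_\omega(t)|\le(1+\delta t^2)^{-1/2}$, so $\delta(\omega_N)$ is tight. Then $\gamma_1(\omega_N)$ is tight, as $Y_{cc}$ has conditional mean $\gamma_1$ and conditional variance $\delta$. The measure $\nu_N$ is supported in $|x|\le\sqrt\delta$, and its mass is the conditional covariance of the tight Gaussian vector $(Y_{bc})_{b\le k}$.

The $F_{t,\theta}$ are bounded and continuous, separate points, and form a family closed under conjugation. The algebra they generate therefore determines probability measures. Thus $(\omega_N,\nu_N)$ converges in distribution, and by (\ref{HP}) the first marginal of the limit is $\mu^0_{HP}$.

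We can repeat the argument with $e_1,\dots,e_k$ replaced by further Gaussian columns. The limit is the same, but now the $w_j$ are independent Gaussian vectors, independent of the spectrum. Finally, the limiting points are simple. So convergence of $(\omega_N,\nu_N)$ implies convergence of each point $1/(\pi x_j)$ in a bounded window, together with its mark. This proves the claim for $q=1$.

For general $q$, assign separate Gaussian columns to each energy. The conditional expectations again factorize, and the same argument applies to the $q$ pairs jointly.
\end{proof}

\section{Linearization and the Dyson equation}\label{secdyson}

\subsection{Composite polynomials}

We use four results on $\C\langle x_1,\dots,x_d\rangle$. An \textit{atom} is a nonconstant polynomial that is not a product of two nonconstant polynomials.
\begin{enumerate}
\item[(A1)] The centralizer of a nonconstant polynomial is of the form $\C[Q]$ \cite{Be}.
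\item[(A2)] If $Q$ is not composite, then $Q-E$ is an atom for all but finitely many $E\in\C$ \cite{Vo}.
\item[(A3)] If $f$ is an atom and $f(0)\ne0$, then for all large $n$, $\det f(Z)$ is an irreducible polynomial in the entries of $Z\in M_n(\C)^d$ \cite{HKV}.
\item[(A4)] If $f(Z)$ and $g(Z)$ have the same eigenvalues for all tuples $Z$ of all sizes, then $fa=ag$ for some polynomial $a\ne0$ \cite{Vo}.
\end{enumerate}

\begin{lem}\label{decomp}
Every nonconstant self-adjoint $P$ equals $p(Q)$, with $p$ real and $Q$ self-adjoint and not composite.
\end{lem}

\begin{proof}
Let $\C[Q]$ be the centralizer of $P$. It is closed under adjoints, so $Q^*$ is an affine function of $Q$. Replacing $Q$ by $Q+Q^*$ or $i(Q-Q^*)$, we may assume that $Q$ is self-adjoint. Then $p$ is real. If $Q=\tilde p(Q')$, then $Q'$ commutes with $P$. So $Q'\in\C[Q]$, and $\tilde p$ has degree one.
\end{proof}

From now on $Q$ is self-adjoint and not composite. For $y\ne Q(0)$ put
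\begin{align*}
\chi_y(Z)=\det(Q(Z)-y)/(Q(0)-y)^n,\qquad Z\in M_n(\C)^d.
\end{align*}
We call $y\ne y'$ \textit{resonant} if $\chi_y=\chi_{y'}$ for all $n$.

\begin{lem}\label{resonance}
For any nonconstant $p$, only finitely many resonant pairs satisfy $p(y)=p(y')$.
\end{lem}

\begin{proof}
Otherwise infinitely many lie on one irreducible component of the curve $(p(y)-p(y'))/(y-y')=0$. The identity $\chi_y=\chi_{y'}$ then holds along that component. Go to infinity on it, along a sequence on which $y'/y\to\zeta$. The equation of the curve shows that $\zeta$ is a root of unity different from $1$.

Let $f$ be the top degree part of $Q$. Evaluate the identity at $y^{1/\deg Q}Z$ and pass to the limit. This gives $\det(1-f(Z))=\det(1-\zeta^{-1}f(Z))$ for all $Z$. By homogeneity and (A4), $\zeta fa=af$ for some $a\ne0$. Comparing leading coefficients in the degree-lexicographic order gives $\zeta=1$, a contradiction.
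\end{proof}

\subsection{Regular energies}

By the self-adjoint linearization trick \cite{An1}, \cite[Chapter 10]{MS}, there are Hermitian matrices $K_0,\dots,K_d\in M_\ell(\C)$ such that
\begin{align*}
L=K_0+\sum_rK_rx_r=\begin{pmatrix}l_0&l^*\\ l&\hat L\end{pmatrix},\qquad Q=l_0-l^*\hat L^{-1}l,
\end{align*}
where $l_0$ is $1\times1$ and $\hat L^{-1}$ has polynomial entries. In particular $\det\hat L(Z)$ does not depend on $Z$. Let $J=e_1e_1^*\in M_\ell(\C)$. Schur's formula reads
\begin{align}\label{schur}
(L-zJ)^{-1}=F(Q-z)^{-1}F^*+D,\qquad F=\binom{1}{-\hat L^{-1}l},\quad D=0\oplus\hat L^{-1}.
\end{align}
Note that $F^*JF=1$. Define
\begin{align*}
\cS[T]=\sum_{r=1}^dK_rTK_r,\qquad \cB_{M_1,M_2}[T]=T-M_1\cS[T]M_2.
\end{align*}
Let $\tau$ be the trace on the algebra of the semicircular elements. For $b\in M_\ell(\C)$ such that $L(s)-b$ is invertible, put $M[b]=(\mathrm{id}\otimes\tau)(L(s)-b)^{-1}$. For $\Im b>0$ it satisfies the Dyson equation \cite{HT,MS}
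\begin{align}\label{dyson}
\big(K_0-b-\cS[M]\big)M=1.
\end{align}
By (\ref{schur}), $M[b]$ is analytic near $b=zJ$ when $\Im z>0$, and so (\ref{dyson}) holds there too. Write $M(z)=M[zJ]$ and $m(z)=M(z)_{11}=\tau((Q(s)-z)^{-1})$.

\begin{lem}\label{regular}
The operator $\cB_{M(z),M(z)}$ is invertible for $\Im z>0$. For all but finitely many $E\in\R$ the following hold:
\begin{enumerate}
\item[(i)] $M$ extends analytically to a neighbourhood of $E$, and $\cB_{M(E),M(E)}$ is invertible;
\item[(ii)] $E\ne Q(0)$, and $\chi_E$ is irreducible for all large $n$.
\end{enumerate}
\end{lem}

\begin{proof}
Differentiating (\ref{dyson}) in the direction $B$ gives $\cB_{M,M}[\partial_BM]=MBM$. As $M$ is invertible, $\cB_{M,M}$ is onto, hence invertible.

By the implicit function theorem, the graph of $M(z)$ is locally the full solution set of the polynomial equation (\ref{dyson}) with $b=zJ$. So the entries of $M(z)$ are algebraic functions (compare \cite{SS}). They therefore continue analytically across all but finitely many real points. The nonzero algebraic function $\det\cB_{M(z),M(z)}$ has finitely many zeros. This gives (i), and (ii) follows from (A2) and (A3).
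\end{proof}

We call these energies \textit{regular}. At a regular energy $\rho(E)=\Im m(E)/\pi$. A \textit{bulk energy} is a regular energy with $\rho(E)>0$. For it we put
\begin{align*}
\Gamma=\frac{\Im M(E)}{\Im m(E)},\qquad \langle B\rangle_E=\tr(\Gamma B),\qquad \kappa=\tr(\Gamma\cS[\Gamma]).
\end{align*}
Note that $\Gamma\ge0$ and $\langle J\rangle_E=1$.

\subsection{The two-body stability operator}

\begin{prop}\label{kernel}
Let $E$ be a bulk energy and $M=M(E)$. The kernels of $\cB_{M,M^*}$ and $\cB_{M^*,M}$ both equal $\C\Gamma$, and $\kappa>0$.

If $E'\ne E$ is a bulk energy not resonant with $E$, then $\cB_{M_1,M_2}$ is invertible for all $M_1\in\{M,M^*\}$ and $M_2\in\{M(E'),M(E')^*\}$.
\end{prop}

\begin{proof}
The imaginary part of (\ref{dyson}) gives
\begin{align*}
\Im M[b]=M[b]\big(\Im b+\cS[\Im M[b]]\big)M[b]^*,
\end{align*}
and the same with $M[b]$ and $M[b]^*$ interchanged in the outer factors. For $\Im b>0$ this shows that the positive maps $M[b]\cS[\cdot]M[b]^*$ and $M[b]^*\cS[\cdot]M[b]$ have spectral radius less than one. By continuity, $M\cS[\cdot]M^*$ and $M^*\cS[\cdot]M$ have spectral radius at most one, and both fix $\Gamma$.

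Let $A_r=MK_r$. The case $A_r=M^*K_r$ is identical, since $M^*$ solves the same equation. The first map is $T\mapsto\sum A_rTA_r^*$, and (\ref{dyson}) gives
\begin{align}\label{pencil}
M(L-EJ)=1+\sum_rA_r^2+\sum_rA_rx_r .
\end{align}
Bring the $A_r$ simultaneously to block triangular form, with diagonal blocks that have no common invariant subspace. Then (\ref{pencil}) factorizes $\chi_E$, with one factor for each block. For a block $(A'_r)$ the factor is
\begin{align}\label{factor}
\det\Big(1+\sum_rC_r\otimes Z_r\Big),\qquad C_r=\Big(1+\sum_{r'}A_{r'}'^2\Big)^{-1}A'_r .
\end{align}
The inverse exists because $E\ne Q(0)$.

Suppose that (\ref{factor}) is constant for all $n$. Then all powers of $\sum C_r\otimes Z_r$ are traceless. Given a word $r_1\cdots r_n$, take $Z_r=\sum_{j:r_j=r}e_{j,j+1}$, with indices modulo $n$. This gives $\tr C_{r_1}\cdots C_{r_n}=0$. Hence the $C_r$ generate a nilpotent algebra and have a common null vector. So do the $A'_r$, and the block is a $1\times1$ zero block.

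Thus every nonzero block gives a nonconstant factor for some $n$, and then, by padding with zeros, for all larger $n$. By Lemma \ref{regular}(ii) there is at most one nonzero block. The nonzero eigenvalues of $\sum A_r\otimes\bar A_r$ are those coming from this block, so the block exists. It defines an irreducible completely positive map with spectral radius one. By the Perron-Frobenius theorem for such maps \cite{EH}, the eigenvalue one is simple, with positive definite left and right eigenvectors. In particular it is algebraically simple. This identifies the kernels.

The functional $T\mapsto\tr(\cS[\Gamma]T)$ is nonzero and invariant under $M\cS[\cdot]M^*$, because $M^*\cS[\Gamma]M=\Gamma$. By algebraic simplicity it does not vanish on $\Gamma$. So $\kappa>0$.

For the last claim we use an argument familiar from matrix product states. Let $(A_r)$ and $(A_r')$ now denote the nonzero blocks of $(M_1K_r)$ and $(M_2^*K_r)$. Conjugating by the square roots of the left Perron eigenvectors, we may assume $\sum A_r^*A_r=1$ and $\sum A_r'^*A_r'=1$. If $\cB_{M_1,M_2}$ is singular, there is $T$ with $\|T\|=1$ and $T=\sum A_r^*TA_r'$. If $\|Tv\|=\|v\|$, then
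\begin{align*}
\|v\|=\Big\|\sum_rA_r^*TA_r'v\Big\|\le\Big(\sum_r\|TA'_rv\|^2\Big)^{1/2}\le\|v\|.
\end{align*}
Equality forces $\|TA_r'v\|=\|A_r'v\|$ and $TA_r'v=A_rTv$. By irreducibility of the two blocks, $T$ is a unitary intertwining them. Then (\ref{factor}) gives $\chi_E=\chi_{E'}$, contrary to assumption.
\end{proof}

\section{Resolvent estimates}\label{secestimates}

\subsection{Local laws}

We write $a\prec b$, or $a=O_\prec(b)$, if for all $\epsilon,n>0$ we have $\mathbb{P}(\|a\|>N^\epsilon b)\le N^{-n}$ for large $N$. An event has \textit{overwhelming probability} if its complement has probability $O(N^{-n})$ for every $n$. Every quantity whose expectation we take is bounded by a polynomial in $N$, $\|X_r\|$ and $\|U\|$. So these bounds pass to expectations.

We identify $B\in M_\ell(\C)$ with $B\otimes I$, and put
\begin{align*}
H=\sum_rK_r\otimes X_r,\qquad G(z)=(K_0-zJ+H)^{-1},\qquad R(z)=(Q(X)-z)^{-1}.
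\end{align*}
Thus $G=FRF^*+D$, with $F$ and $D$ evaluated at $X$. We write $G_{ij}\in M_\ell(\C)$ for the blocks of $G$, and $g=N^{-1}\sum_iG_{ii}$. With overwhelming probability $\|X_r\|\le3$ for all $r$ \cite{EY}, and then $F$ and $D$ are bounded. With $\eta=\Im z>0$ we have $\Im G=\eta FR^*RF^*$, and hence
\begin{align}\label{ward}
G^*G+GG^*\le C\big(1+\eta^{-1}\Im G\big).
\end{align}

\begin{prop}\label{locallaw}
Let $E$ be regular. There is $c>0$ such that for every $\epsilon>0$, uniformly for $|\Re z-E|\le c$ and $N^{-1+\epsilon}\le\eta\le1$,
\begin{align*}
\max_{i,j}\|G_{ij}(z)-\delta_{ij}M(z)\|\prec(N\eta)^{-1/2}.
\end{align*}
\end{prop}

The proof is in the appendix. Below, $\Re z$ is always within $c$ of a regular energy. Let $U$ be a probe and $u=e_1\otimes U$, so that $Gu=FRU$ and $u^*Gu=U^*RU$. Proposition \ref{locallaw}, (\ref{ward}) and concentration of Gaussian linear and quadratic forms give
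\begin{align}\label{isotropic}
U^*R(z)U=m(z)I+O_\prec\big((N\eta)^{-1/2}\big),\qquad \eta\ge N^{-1+\epsilon}.
\end{align}
Let $v,v'$ be coordinate vectors of $\C^\ell\otimes\C^N$ or columns of $u$. Then, for $N^{-5/4}\le\eta\le1$,
\begin{align}\label{bounds}
v^*Gv'\prec1+\frac1{N\eta},\qquad \|Gv\|^2+\|G^*v\|^2+\frac1N\|G\|_{\HS}^2\prec\frac1\eta\Big(1+\frac1{N\eta}\Big).
\end{align}
For $\eta\ge N^{-1+\epsilon}$ this follows in the same way as (\ref{isotropic}). For smaller $\eta$, use that $\eta\,\Im v^*Gv$ increases with $\eta$, and integrate the inequality $|\partial_\eta v^*Gv'|\le\eta^{-1}(\Im v^*Gv\,\Im v'^*Gv')^{1/2}$.

A \textit{modification} of $X$ multiplies the entries of all the $X_r$ at one position $\{i,j\}$ by a number in $[0,1]$. It perturbs $H$ by a matrix with boundedly many nonzero entries, each $O_\prec(N^{-1/2})$. By the resolvent identity, (\ref{bounds}) holds uniformly over modifications.

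Let $\partial_{rij}$ be the derivative in the direction of the matrix unit $e_{ij}$ in $X_r$, so that $\partial_{rij}G=-G(K_r\otimes e_{ij})G$. We say that a function $\varphi$ of $X$ has \textit{size} $b$ if $\varphi$ and its partial derivatives of order at most two are $O_\prec(b)$, uniformly over modifications. Taylor expansion in the entries at position $\{i,j\}$ then gives
\begin{align}\label{ibp}
\E\big[X_r(i,j)\varphi\big]=N^{-1}\E\,\partial_{rji}\varphi+O_\prec(N^{-3/2}b).
\end{align}

\begin{lem}\label{averaged}
For $N^{-1+\epsilon}\le\eta\le N^{-3/4}$ we have $\E\|g-M\|^2+\|\E g-M\|\prec(N\eta)^{-2}$.
\end{lem}

\begin{proof}
Put $\Delta=1-(K_0-zJ-\cS[g])g=N^{-1}\sum_{i,j}H_{ij}G_{ji}+\cS[g]g$. For $\varphi$ of size one, (\ref{ibp}) gives
\begin{align*}
\E[\Delta\varphi]=N^{-2}\sum_{r,i,j}K_r\,\E\big[G_{ji}\,\partial_{rji}\varphi\big]+O_\prec(N^{-1/2}).
\end{align*}
Taking $\varphi=1$ gives $\E\Delta\prec N^{-1/2}\le(N\eta)^{-2}$.

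Next let $\varphi$ be the conjugate of an entry of $\Delta$, which is a polynomial in the entries of $g^*$. The derivatives $\partial_{rji}g^*$ are built from the $(i,j)$ blocks of matrices $N^{-1}G^*BG^*$ with $B\in M_\ell(\C)$. By Cauchy-Schwarz the sum is $O_\prec(N^{-3}\|G\|\,\|G\|_{\HS}^2)=O_\prec((N\eta)^{-2})$. Hence $\E\|\Delta\|^2\prec(N\eta)^{-2}$.

By (\ref{dyson}),
\begin{align*}
\cB_{M,M}[g-M]=-M\Delta+M\cS[g-M](g-M).
\end{align*}
The inverse of $\cB_{M,M}$ is bounded, and $g-M$ is small by Proposition \ref{locallaw}. So $\|g-M\|\le C\|\Delta\|$ with overwhelming probability. This proves the first bound. Taking the expectation of the last display proves the second.
\end{proof}

\subsection{Thermalization in a spectral window}

Fix distinct, pairwise non-resonant bulk energies $E_1,\dots,E_q$. Let $\Pi^a_\eta$ be the spectral projection of $Q(X)$ onto $[E_a-\eta,E_a+\eta]$, and let $\Pi^a=\Pi^a_{\eta_0}$ with $\eta_0=N^{-7/8}$. We shall use that, for every real $t$ and every vector $v$,
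\begin{align}\label{outside}
\|(1-\Pi^a_\eta)R(E_a+it)v\|\le\sqrt2\,\|R(E_a+i\eta)v\|.
\end{align}

\begin{prop}\label{eth}
For every $B\in M_\ell(\C)$ and $a,b\le q$,
\begin{align*}
\E\big\|\Pi^a\big(F^*BF-\delta_{ab}\langle B\rangle_{E_a}\big)\Pi^b\big\|_{\HS}^2\prec N^{-1/16}.
\end{align*}
\end{prop}

\begin{proof}
If $a=b$, we subtract a multiple of $J$ and assume $\langle B\rangle_{E_a}=0$. Put $\beta=F^*BF$. For $\eta_0\le\eta\le N^{-3/4}$ let $\Lambda(\eta)^2=\E\|\Pi^a_\eta\beta\Pi^b_\eta\|_{\HS}^2$.

For each choice of signs put $z_1=E_a\pm i\eta$ and $z_2=E_b\pm i\eta$, and let $G_i,R_i,g_i$ be evaluated at $z_i$. Let $M_1$ be $M(E_a)$ or $M(E_a)^*$ according to the sign, and similarly for $M_2$. Define
\begin{align*}
\mathcal{T}=N^{-1}\sum_i(G_1BG_2)_{ii}.
\end{align*}
By (\ref{bounds}), the entries of $G_1BG_2$ have size $\eta^{-1}$. Apply (\ref{ibp}) to the identity $(K_0-z_1J+H)G_1BG_2=BG_2$. This gives
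\begin{align*}
\E\big[(K_0-z_1J-\cS[g_1])\mathcal{T}-\cS[\mathcal{T}]g_2\big]=B\,\E g_2+O_\prec(N^{-1/2}\eta^{-1}).
\end{align*}
We replace $z_1$ by $E_a$ and $g_i$ by $M_i$, using Lemma \ref{averaged} and $\eta\le(N\eta)^{-1}$. The result is
\begin{align}\label{twobody}
\cB_{M_1,M_2}[\E\mathcal{T}]\prec N^{-1/2}\eta^{-1}+(N\eta)^{-1}\|\mathcal{T}\|_{L^2}.
\end{align}
By Lemma \ref{regular} and Proposition \ref{kernel}, the functional $T\mapsto\tr(TB^*)$ vanishes on the kernel of $\cB_{M_1,M_2}$, for every choice of signs. So $\tr(\E\mathcal{T}B^*)$ obeys the bound (\ref{twobody}) as well. On the other hand,
\begin{align*}
\|\Pi^a_\eta\beta\Pi^b_\eta\|_{\HS}^2\le4\eta^2\tr\big(\Im G(E_a+i\eta)\,B\,\Im G(E_b+i\eta)\,B^*\big),
\end{align*}
and the trace is a linear combination of the four quantities $N\tr(\mathcal{T}B^*)$. Hence
\begin{align}\label{bootstrap}
\Lambda(\eta)^2\prec N^{-1/4}+\eta\max_{\pm,\pm}\|\mathcal{T}\|_{L^2}.
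\end{align}

Since $\mathcal{T}\prec\eta^{-1}$, this gives $\Lambda(\eta_1)\prec1$ for $\eta_1=N^{-3/4}$. Now take $\eta=\eta_0$. The entries of $\mathcal{T}$ have the form $N^{-1}\tr(G_1BG_2B')$. Write
\begin{align*}
G_1=FR_1\Pi^a_{\eta_1}F^*+G_1',\qquad G_2=F\Pi^b_{\eta_1}R_2F^*+G_2'.
\end{align*}
By (\ref{outside}) and (\ref{bounds}), $\|G_i'\|_{\HS}^2\prec N/\eta_1$. So the terms containing some $G_i'$ contribute $O_\prec((\eta_0\eta_1)^{-1/2})$. With overwhelming probability, the remaining term is at most
\begin{align*}
CN^{-1}\|\Pi^a_{\eta_1}\beta\Pi^b_{\eta_1}\|_{\HS}\,\|R_2\|\,\|R_1\|_{\HS}.
\end{align*}
Therefore
\begin{align*}
\eta_0\|\mathcal{T}\|_{L^2}\prec(\eta_0/\eta_1)^{1/2}+(N\eta_0)^{-1/2}\Lambda(\eta_1)\prec N^{-1/16},
\end{align*}
and (\ref{bootstrap}) finishes the proof.
\end{proof}

\section{Asymptotic invariance and convergence to the Hua-Pickrell measure}\label{secinvariance}

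We keep the energies $E_1,\dots,E_q$ and put $m_a=m(E_a)$. The goal of this section is the following result.

\begin{thm}\label{cauchy}
With probability tending to one, no $E_a$ is an eigenvalue of $\mathsf{H}=Q(X)$. For every probe with $k$ columns, the matrices (\ref{corner}) converge jointly in distribution to independent copies of $\mathsf{C}_k$.
\end{thm}

\subsection{The vector field}

Fix a small $\sigma>0$. Constants $C$ appearing in exponents do not depend on $\sigma$. Put $\varepsilon=N^{-1-\sigma}$ and
\begin{align*}
\mathsf{Y}^a=U^*R(E_a+i\varepsilon)U,\qquad V_a=(\mathsf{Y}^a-m_a)(\mathsf{Y}^a-\bar m_a)^{-1}.
\end{align*}
Since $\Im\mathsf{Y}^a\ge0$, we have $\|V_a\|\le1$ and $\|(\mathsf{Y}^a-\bar m_a)^{-1}\|\le1/\Im m_a$. We shall rotate $V_1$ and leave the other $V_a$ fixed.

Below, $\kappa$ and $\langle\cdot\rangle$ refer to $E_1$, and a subscript $\eta$ indicates the spectral parameter $E_1+i\eta$. Let $\mathcal{I}$ be the set of the numbers $2^jN^{-1+\sigma}$, $j\ge0$, that do not exceed $N^{-1+2\sigma}$. Fix a Hermitian $k\times k$ matrix $A$. For $\eta\in\mathcal{I}$ define
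\begin{align*}
S_\eta=\eta^2R_\eta UAU^*R_\eta^*,\qquad T_\eta=\eta^2G_\eta uAu^*G_\eta^*=FS_\eta F^*.
\end{align*}
With $\tr_\ell$ the partial trace over $\C^\ell$, we define vector fields on the space of Hermitian tuples by
\begin{align*}
\xi_\eta=\big(\tr_\ell(K_rT_\eta)\big)_{r\le d},\qquad \xi=|\mathcal{I}|^{-1}\sum_{\eta\in\mathcal{I}}\xi_\eta.
\end{align*}
We write $\partial_\xi$ for the derivative along $\xi$, $\nabla\xi$ for the Jacobian, and $\Tr$ for the trace of a linear map on a space of matrices. We write $a\approx b$ if $\E\|a-b\|=O(N^{-1/40})$.

\begin{lem}\label{reduction}
For $\sigma$ small enough, uniformly in $\eta,\eta'\in\mathcal{I}$,
\begin{align}
\partial_{\xi_\eta}\mathsf{Y}^a&\approx-\delta_{a1}\,\kappa\,U^*R_\varepsilon S_\eta R_\varepsilon U,\label{red1}\\
\Tr(\nabla\xi_\eta\nabla\xi_{\eta'})&\approx2\kappa^2\,\Re\Big[\tr(R_\eta R_{\eta'})\tr(S_\eta S_{\eta'})+\tr(R_\eta S_{\eta'})\tr(R_{\eta'}^*S_\eta)\Big].\label{red2}
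\end{align}
\end{lem}

\begin{proof}
Moving $X$ in the direction $(\tr_\ell(K_rT))_r$ changes $H$ at rate
\begin{align*}
\mathcal{R}(T)=\sum_rK_r\otimes\tr_\ell(K_rT)=\sum_\mu B_\mu TB'_\mu.
\end{align*}
Here $\mu=(r,i,j)$ with $i,j\le\ell$, $B_\mu=K_re_{ij}$ and $B_\mu'=K_re_{ji}$. Note that
\begin{align}\label{kappa}
\sum_\mu\langle B_\mu\rangle\langle B_\mu'\rangle=\sum_r\tr(\Gamma K_r\Gamma K_r)=\kappa.
\end{align}
With $G^a=G(E_a+i\varepsilon)$ we have
\begin{align}\label{exact1}
\partial_{\xi_\eta}\mathsf{Y}^a=-\sum_\mu u^*G^aB_\mu T_\eta B_\mu'G^au.
\end{align}
If $H$ moves at rate $Z$, then $T_\eta$ moves at rate $-\mathcal{A}_\eta(Z)$, where $\mathcal{A}_\eta(Z)=G_\eta ZT_\eta+T_\eta ZG_\eta^*$. Complexifying and using cyclicity of the trace, we get $\Tr(\nabla\xi_\eta\nabla\xi_{\eta'})=\Tr(\mathcal{R}\mathcal{A}_\eta\mathcal{R}\mathcal{A}_{\eta'})$. The map $Z\mapsto bZc$ has trace $\tr b\,\tr c$. Hence
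\begin{align}\label{exact2}
\Tr(\nabla\xi_\eta\nabla\xi_{\eta'})=\sum_{\mu,\nu}\ \sum_{(b,c),(b',c')}\tr(B_\mu bB_\nu b')\,\tr(c'B_\nu'cB_\mu'),
\end{align}
where $(b,c)\in\{(G_\eta,T_\eta),(T_\eta,G_\eta^*)\}$, and $(b',c')$ ranges over the same pairs at $\eta'$.

The powers of $N$ cancel if we express (\ref{exact1}) and (\ref{exact2}) through the matrices
\begin{align*}
N^{-1}G_\eta,\qquad NT_\eta,\qquad N^{-1/2}G^au,\qquad N^{-1/2}u^*G^a.
\end{align*}
By (\ref{bounds}), these have Hilbert-Schmidt norm $O_\prec(N^{C\sigma})$. In each of them, replace $G$ by $FRF^*$ and insert next to every $R$ the projection $\Pi^a$ of its energy. By (\ref{outside}) and $(N\eta_0)^{-1/2}=N^{-1/16}$, this changes them by $O_\prec(N^{C\sigma-1/16})$ in Hilbert-Schmidt norm.

Every $B\in\{B_\mu,B_\mu'\}$ now appears in the form $\Pi^aF^*BF\Pi^b$, with at least one of $a,b$ equal to $1$. By Proposition \ref{eth}, we may replace this by $\delta_{ab}\langle B\rangle\Pi^a$ with a total error $O_\prec(N^{C\sigma-1/32})$ in $L^1$. We then remove the projections and use (\ref{kappa}). This gives (\ref{red1}). It also gives (\ref{red2}), the four terms of (\ref{exact2}) forming two conjugate pairs.
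\end{proof}

\begin{lem}\label{rotation}
We have $\E\big\|\partial_\xi V_a+2i\,\delta_{a1}\,\kappa\,\Im m_1\,V_1A\big\|\to0$.
\end{lem}

\begin{proof}
Put $\mathsf{W}_a=(\mathsf{Y}^a-\bar m_a)^{-1}$, so that $\partial_\xi V_a=2i\Im m_a\,\mathsf{W}_a(\partial_\xi\mathsf{Y}^a)\mathsf{W}_a$. For $a\ne1$ the claim follows from (\ref{red1}). For $a=1$, let $\mathsf{Y}_\eta=U^*R_\eta U$. The resolvent identity gives
\begin{align*}
U^*R_\varepsilon S_\eta R_\varepsilon U=\frac{\eta^2}{\eta^2-\varepsilon^2}\,(\mathsf{Y}^1-\mathsf{Y}_\eta)A(\mathsf{Y}^1-\mathsf{Y}_\eta^*).
\end{align*}
By (\ref{isotropic}), $\mathsf{Y}_\eta=m_1+O_\prec(N^{-\sigma/2})$. Hence $\mathsf{W}_1(\mathsf{Y}^1-\mathsf{Y}_\eta)=V_1+O_\prec(N^{-\sigma/2})$ and $(\mathsf{Y}^1-\mathsf{Y}_\eta^*)\mathsf{W}_1=1+O_\prec(N^{-\sigma/2})$. Now use (\ref{red1}) and average over $\eta$.
\end{proof}

\subsection{The cost of the rotation}

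\begin{lem}\label{stein}
For every smooth function $f$ of $(V_1,\dots,V_q)$ we have $\E\,\partial_\xi f\to0$.
\end{lem}

\begin{proof}
For a vector field $\zeta$ define the Gaussian divergence
\begin{align*}
\nabla^*\zeta=N\sum_r\tr(X_r\zeta_r)-\sum_{r,i,j}\partial_{rij}\zeta_r(i,j).
\end{align*}
Suppose that the entries of $\zeta$ have size $N^{-2+C\sigma}$ and that $\varphi$ has size $N^{C\sigma}$. Summing (\ref{ibp}) gives
\begin{align}\label{ibp2}
\E[\varphi\,\nabla^*\zeta]=\E\,\partial_\zeta\varphi+O_\prec(N^{-1/2+C\sigma}).
\end{align}

We check these hypotheses in the cases we need. The entries of $\xi_\eta$ and all their derivatives are $\eta^2$ times bounded sums of products of the bilinear forms in (\ref{bounds}). So the entries of $\xi$, and those of $\partial_\xi\xi$, have size $N^{-2+C\sigma}$. By (\ref{bounds}) again, $f$ has size $N^{C\sigma}$.

The function $\nabla^*\xi$ also has size $N^{C\sigma}$. For its second term this follows from the bound on the entries. Its first term is the average over $\eta$ of $N\eta^2\tr(Au^*G_\eta^*HG_\eta u)$, and $G_\eta u$ and its derivatives have norm $O_\prec(\eta^{-1/2})$.

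By (\ref{ibp2}) with $\varphi=f$, it suffices to show that $\E(\nabla^*\xi)^2\to0$. Direct differentiation gives
\begin{align*}
\partial_\xi\nabla^*\xi=N\sum_r\|\xi_r\|_{\HS}^2+\nabla^*(\partial_\xi\xi)+\Tr(\nabla\xi\nabla\xi).
\end{align*}
The first term is $O_\prec(N^{-1+C\sigma})$. Apply (\ref{ibp2}) with $(\varphi,\zeta)=(\nabla^*\xi,\xi)$ and with $(\varphi,\zeta)=(1,\partial_\xi\xi)$. We obtain
\begin{align}\label{variance}
\E(\nabla^*\xi)^2=|\mathcal{I}|^{-2}\sum_{\eta,\eta'\in\mathcal{I}}\E\Tr(\nabla\xi_\eta\nabla\xi_{\eta'})+o(1).
\end{align}
We estimate the two terms of (\ref{red2}). By symmetry we may assume $\eta\le\eta'$. The resolvent identity and (\ref{isotropic}) give
\begin{align}\label{pair}
U^*R_\eta^*R_{\eta'}U=\frac{2\Im m_1+O_\prec(N^{-\sigma/2})}{\eta+\eta'}.
\end{align}

\textit{The first term.} By (\ref{pair}),
\begin{align*}
\tr(S_\eta S_{\eta'})=\frac{\eta^2\eta'^2}{(\eta+\eta')^2}\Big(4(\Im m_1)^2\tr A^2+O_\prec(N^{-\sigma/2})\Big),
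\end{align*}
and the prefactor is at most $\eta^2$. The quantity $\tr(R_\eta R_{\eta'})$ is a difference quotient of $\tr R(z)=Ng_{11}(z)$ if $\eta'\ge2\eta$. It is the derivative of this function if $\eta'=\eta$. By Lemma \ref{averaged}, together with Cauchy's formula in the second case,
\begin{align*}
\eta^2\|\tr(R_\eta R_{\eta'})\|_{L^2}\prec1,\qquad \eta^2|\E\tr(R_\eta R_{\eta'})|\prec N\eta^2+(N\eta')^{-1}.
\end{align*}
So the first term has expectation $O_\prec(N^{-\sigma/2})$.

\textit{The second term.} The following bounds hold with overwhelming probability, with a constant $C$ independent of $N$. Since $\|R_{\eta'}\|\le1/\eta'$, (\ref{pair}) gives $|\tr(R_{\eta'}^*S_\eta)|\le C\eta/\eta'$. Moreover $|\tr(R_\eta S_{\eta'})|\le C$. For $\eta'=\eta$ this follows in the same way. For $\eta'\ge2\eta$, write
\begin{align*}
\tr(R_\eta S_{\eta'})=\frac{\eta'^2}{i(\eta'-\eta)}\tr\big(AU^*R_{\eta'}^*(R_{\eta'}-R_\eta)U\big)
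\end{align*}
and use (\ref{pair}). So the second term has expectation at most $C\eta/\eta'+o(1)$ in absolute value.

The sum of $\eta/\eta'$ over $\eta\le\eta'$ in $\mathcal{I}$ is at most $2|\mathcal{I}|$. Hence (\ref{variance}) is at most $C/|\mathcal{I}|+o(1)$, which tends to zero.
\end{proof}

\subsection{Passing to the real axis and to the boundary}

\begin{proof}[Proof of Theorem \ref{cauchy}]
The $V_a$ lie in a compact set. Let $\pi$ be a limit point of their joint law. Since $\kappa>0$, Lemmas \ref{rotation} and \ref{stein} show that
\begin{align*}
\int\frac{d}{dt}\Big|_{t=0}f(V_1e^{itA},V_2,\dots,V_q)\,d\pi=0
\end{align*}
for all smooth $f$ and Hermitian $A$. The same holds for every index in place of $1$. So $\pi$ is invariant under right multiplication by $\mathbb{U}(k)^q$.

In particular $\pi$ is invariant under $V_a\mapsto e^{i\theta}V_a$, and therefore $1-V_a$ is $\pi$-almost surely invertible. As $\mathsf{Y}^a-\bar m_a=2i\Im m_a(1-V_a)^{-1}$, it follows that $\mathsf{Y}^a$ is tight.

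Apply this to the probe with a single Gaussian column. Then $\mathsf{Y}^a=\sum c_j|\zeta_j|^2$, where $c_j=(N(y_j-E_a-i\varepsilon))^{-1}$ and the $y_j$ are the eigenvalues of $Q(X)$. Given $X$, the $|\zeta_j|^2$ are independent and have densities bounded by one. So
\begin{align*}
\mathbb{P}\big(|\mathsf{Y}^a|\le t\,\big|\,X\big)\le\frac{2t}{\max_j|c_j|},
\end{align*}
and $\max_j|c_j|$ is tight. Thus, with probability tending to one, there is no eigenvalue within $\eta_*=N^{-1-\sigma/4}$ of $E_a$.

On this event, for any probe, (\ref{outside}) and (\ref{bounds}) give
\begin{align*}
\|U^*R(E_a)U-\mathsf{Y}^a\|\le\varepsilon\|R(E_a)U\|^2\le2\varepsilon\|R(E_a+i\eta_*)U\|^2\prec N^{-\sigma/2}.
\end{align*}
So $V_a$ differs by $o(1)$ in probability from the unitary matrix $(Y^a-i)(Y^a+i)^{-1}$. Hence $\pi$ is carried by $\mathbb{U}(k)^q$. Being invariant, it is Haar measure. Inverting the Cayley transform completes the proof.
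\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal{E}$ consist of the real critical values of $p$, the values of $p$ at non-regular energies, and the values $p(y)=p(y')$ at real resonant pairs. This set is finite by Lemmas \ref{resonance} and \ref{regular}.

Let $E\notin\mathcal{E}$. The real solutions $y$ of $p(y)=E$ are simple, regular and pairwise non-resonant. The eigenvalues of $P(X)$ within $O(1/N)$ of $E$ are the images of the eigenvalues of $Q(X)$ within $O(1/N)$ of these solutions.

If $\rho(y)=0$, then $\Im m(y+i\eta_0)=O(\eta_0)$. By Lemma \ref{averaged}, the expected number of eigenvalues of $Q(X)$ within $\eta_0$ of $y$ is at most
\begin{align*}
2N\eta_0\,\E\,\Im g_{11}(y+i\eta_0)\prec N\eta_0^2+(N\eta_0)^{-1}.
\end{align*}
This tends to zero, so such solutions contribute nothing.

The other solutions are bulk energies. Theorem \ref{cauchy} and Proposition \ref{criterion} give independent marked sine processes of intensities $\rho(y)$ around them. The map $p$ dilates these by $p'(y)$, and the sine process is symmetric under reflection. Their superposition is simple. So with probability tending to one the eigenvalues of $P(X)$ in a bounded window are simple, and their eigenvectors are those of $Q(X)$.
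\end{proof}

\section{Appendix}

\subsection{Proof of the entrywise local law}

Proposition \ref{locallaw} is the entrywise law of \cite{EKN}, localized near one regular energy. We include the standard Schur complement argument for completeness.

\begin{proof}[Proof of Proposition \ref{locallaw}]
We allow $X$ to be replaced by $tX$ with $t\in[0,1]$. This replaces $s$ by $ts$ and $\cS$ by $t^2\cS$, and we suppress $t$ in the notation. Consider the parameter set
\begin{align*}
\big\{(t,E+i):0\le t\le1\big\}\cup\big\{(1,z):|\Re z-E|\le c,\ N^{-1+\epsilon}\le\Im z\le1\big\}.
\end{align*}
The first assertion of Lemma \ref{regular} holds for each $t$, with the same proof. So if $c$ is small, $M$, $M^{-1}$ and $\cB_{M,M}^{-1}$ are bounded on this set, uniformly in $N$.

Put $\Psi=(N\eta)^{-1/2}$ and $\Theta=\max_{i,j}\|G_{ij}-\delta_{ij}M\|$. We claim that $\mathbf{1}(\Theta\le c_0)\,\Theta\prec\Psi$ for a small constant $c_0$.

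Let $G^{(i)}$ be defined like $G$, from the matrices $X_r$ with row and column $i$ removed. It also satisfies (\ref{ward}), and
\begin{align*}
G^{(i)}_{jl}=G_{jl}-G_{ji}G_{ii}^{-1}G_{il}.
\end{align*}
On the event $\Theta\le c_0$ the blocks of $G^{(i)}$ are therefore bounded. By (\ref{ward}), $\sum_l\|G^{(i)}_{lj}\|^2\prec\eta^{-1}$ and $N^{-1}\sum_{j\ne i}G^{(i)}_{jj}=g+O_\prec(\Psi^2)$. Schur's formulas are
\begin{align*}
G_{ii}^{-1}=K_0-zJ+H_{ii}-\sum_{j,l\ne i}H_{ij}G^{(i)}_{jl}H_{li},\qquad
G_{ij}=-G_{ii}\sum_{l\ne i}H_{il}G^{(i)}_{lj}\quad(j\ne i).
\end{align*}
The $H_{il}$, $l\ne i$, are independent and centred, and they are independent of $G^{(i)}$. Moreover $\E H_{il}TH_{li}=N^{-1}\cS[T]$. The moment bounds for linear and quadratic forms in independent variables \cite{EY} give, on our event,
\begin{align*}
G_{ij}\prec\Psi\quad(j\ne i),\qquad G_{ii}^{-1}=M^{-1}-\cS[g-M]+O_\prec(\Psi).
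\end{align*}
Thus $G_{ii}-M=M\cS[g-M]G_{ii}+O_\prec(\Psi)$. Averaging over $i$ gives
\begin{align*}
\cB_{M,M}[g-M]=M\cS[g-M](g-M)+O_\prec(\Psi).
\end{align*}
For small $c_0$ this implies $g-M\prec\Psi$, and the claim follows.

With overwhelming probability, $\Theta$ is Lipschitz in $(t,z)$ with a constant polynomial in $N$. A union bound over a fine grid shows that the claim holds simultaneously for all parameters. Since $\Psi\le N^{-\epsilon/2}$, the function $\Theta$ then avoids the interval $[c_0/2,c_0]$. It vanishes at $t=0$, and the parameter set is connected. Hence $\Theta\le c_0$ throughout, and $\Theta\prec\Psi$.
\end{proof}

\end{document}
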